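\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\setlist{itemsep=1pt,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\opt}{\textsl{opt}}
\newcommand{\cost}{\textup{cost}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gl}{G^{\circ}}

\begin{document}

\title{A $(\frac32+\eps)$-Approximation Algorithm for Matching Augmentation\\
and for Minimum-Cost 2-Edge-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we give a deterministic polynomial-time
$(\frac32+\eps)$-approximation algorithm for the matching augmentation problem
(MAP). This improves on the guarantee of $\frac53$ due to Cheriyan, Cummings,
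Dippel and Zhu, and on the later guarantee of $\frac{13}{8}$ due to Garg,
Hommelsheim and Megow.

The algorithm needs no assumption on the costs. It finds a 2-edge connected
spanning subgraph of cost at most $\frac32+\eps$ times the optimum in any
multi-graph with nonnegative edge costs. For this problem the best previous
guarantee was~2, due to Khuller and Vishkin.
\end{abstract}

\section{Introduction}

In the minimum-cost 2-ECSS problem we are given a multi-graph $G$ with
nonnegative rational edge costs. We seek a cheapest spanning subgraph that is
2-edge connected, using each edge at most once. We write $\opt$ for its cost.
Khuller and Vishkin \cite{KV} gave a 2-approximation algorithm, and Jain
\cite{Jain} obtained the same factor for general survivable network design.
Improving the factor for 2-ECSS is a long-standing open problem; see
\cite{FKK,HK} for recent accounts.

\subsection{MAP, FAP and general costs}

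Much of the work on this question restricts the costs to zero and one. The
zero-cost edges may then be assumed to form a forest, which gives the
\emph{Forest Augmentation Problem} (FAP). If the forest is a spanning tree we
get the \emph{Tree Augmentation Problem} (TAP), and if it is a matching we get
the \emph{Matching Augmentation Problem} (MAP).

The first guarantee below~2 for MAP was $\frac74$ \cite{CDGKN}. Cheriyan,
Cummings, Dippel and Zhu \cite{CCDZ} improved it to $\frac53$, and Garg,
Hommelsheim and Megow \cite{GHM} to $\frac{13}8$. Relative to the cut LP, the
algorithm of Bamas, Drygala and Svensson \cite{BDS} achieves $\frac{59}{33}$
\cite{AM}. For FAP, Grandoni, Jabal Ameli and Traub \cite{GJT} obtained
$1.9973$, and Hommelsheim \cite{Hom} obtained $1.9955$. Hommelsheim and
Kollenberg \cite{HK} recently proved a guarantee of $2-\frac1{5M+3}$ when all
costs lie in $[1,M]$.

\subsection{Previous literature and possible approaches}

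The algorithms of \cite{CDGKN,CCDZ,GHM} remove certain obstructions, compute a
minimum-cost 2-edge cover, and then cover its bridges and glue its components.
Their analysis examines small components of the cover, and it depends on the
zero-cost edges forming a matching.

Other methods are available when the zero-cost edges form a spanning tree and
the remaining edges are weighted. Adjiashvili \cite{Adj} beat the factor~2 for
bounded weights by splitting off subproblems that can be solved exactly. Traub
and Zenklusen \cite{TZ} reached $\frac32+\eps$ for all weights by a local search
whose potential charges an edge either once or $\frac32$ times its cost. The
guarantee for that problem is now $1.49$ \cite{CDKS}. For FAP, the paper
\cite{GJT} improves a directed solution by a relative greedy method.

The difficulty in extending these methods is that they improve a solution by
inserting 2-edge connected pieces. Without a free spanning tree, the optimum may
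be a single Hamiltonian cycle, which contains no smaller such piece.

\subsection{Our results and techniques}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm that,
given a 2-edge connected multi-graph with nonnegative rational edge costs, finds
a 2-ECSS of cost at most $(\frac32+\eps)\,\opt$. In particular, MAP and FAP have
$(\frac32+\eps)$-approximation algorithms.
\end{theorem}

The proof has three parts.
\begin{enumerate}[(i)]
\item \textbf{Local search.} We relax the problem by allowing some nodes, called
\emph{anchors}, to be attached to an imaginary root at a large fixed price. A
long path becomes a valid piece once its two ends are anchors. We start from the
directed solution of \cite{KV} and use the potential of \cite{TZ}. A cycle-cover
argument shows that a bounded improving piece exists unless the cost is already
within $\frac32+\eps$ of every competitor.

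\item \textbf{Bridge covering.} There are few anchors, so the bridges of the
result lie on few paths. Consider a short section of such a path. If the optimum
spends a lot there, then covering the bridges is cheap in comparison. Otherwise
the section can be solved again by enumeration. A dynamic program chooses among
these options.

\item \textbf{Gluing the levels.} The first two parts suffice when the positive
costs have bounded ratio, as in MAP and FAP. For general costs we process the
edges in levels, from cheap to expensive. A bridge is not repaired at once.
Instead, the price of its repair is passed to the next level as the cost of a
parallel edge. The averaging over offsets that we use here and in (ii) is the
standard shifting technique \cite{Baker}.
\end{enumerate}

We do not remove the $\eps$, and the exponent of the running time is a very large
function of $\eps$. Our guarantee is relative to $\opt$ and gives no bound for the
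cut LP. It does not improve the smaller ratios known for tree augmentation
\cite{CDKS} or for unit costs \cite{Bosch}.

\section{Preliminaries}

Graphs may have parallel edges, and loops created by contraction are deleted. We
often identify a spanning subgraph with its edge set. We write $\delta_Y(X)$ for
the edges of $Y$ with exactly one end in the node set $X$, and $V(J)$ for the ends
of the edges in $J$.

Throughout, $k$ is a sufficiently large integer depending only on $\eps$, and
\[
\beta=\tfrac32+\tfrac1k,\qquad K=k^2,\qquad \Lambda=k^3,\qquad
W=\Lambda^{k^4},\qquad \ell=3kKW .
\]
Constants hidden by $O(\cdot)$ do not depend on $k$.

\subsection{2EC graphs, blocks and bridges}

We abbreviate ``2-edge connected'' to 2EC, and we regard a single node as 2EC. A
\emph{block} of a graph is a connected component that remains after all bridges
are deleted. Thus blocks are 2EC and may be single nodes. The next lemma is a form
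of the uncontraction lemma of \cite{CCDZ}.

\begin{lemma}\label{lem:uncontract}
Let $V_1,\dots,V_q$ be disjoint node sets, each inducing a connected subgraph of
$Y$. Suppose that contracting each of them gives a 2EC graph. Then $Y$ is
connected, and every bridge of $Y$ is a bridge of some $Y[V_t]$.
\end{lemma}
\begin{proof}
A cut that splits no $V_t$ is a cut of the contracted graph, so it has at least two
edges. A cut that splits $V_t$ contains a nonempty cut of $Y[V_t]$.
\end{proof}

\begin{theorem}[Bermond, Jackson and Jaeger \cite{BJJ}]\label{thm:cover}
Every bridgeless graph has a list of cycles such that each edge lies in exactly
four cycles of the list.
\end{theorem}

Here cycles repeat no node, and two parallel edges form a cycle. Seymour's theorem
on sums of circuits \cite{Seymour} would serve equally well.

\subsection{Instances and anchors}

\begin{defn}
An \emph{instance} is a 2EC graph $G=(V,E)$ with three kinds of edges. The
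\emph{forest edges} have cost zero and form a forest $F$. A forest edge may have
one \emph{twin}, a parallel edge of arbitrary nonnegative cost. All other edges
are \emph{links}, and they have positive cost. A \emph{solution} is a 2-ECSS that
contains $F$.
\end{defn}

\begin{defn}
An instance is \emph{$\lambda$-separated} if every link is either \emph{light},
with cost in $(\lambda/W,\lambda]$, or \emph{heavy}, with cost at least
$\Lambda\lambda$. We write $\Gl$ for $G$ without its heavy links.
\end{defn}

\begin{defn}
For $Z\subseteq V$, an edge set $Y$ is \emph{$Z$-anchored} if
$|\delta_Y(X)|\ge2$ for every nonempty $X\subseteq V-Z$. For a
$\lambda$-separated instance, let
\[
\mu(G)=\min\{\cost(Y)+K\lambda|Z| \;:\; Z\subseteq V,\ Y\subseteq E(\Gl)
\text{ is $Z$-anchored}\}.
\]
\end{defn}

The nodes of $Z$ are the \emph{anchors}. Taking $X=V$ shows that $Z$ is nonempty.
A 2-ECSS is $Z$-anchored for every nonempty $Z$. If $Y\cup J$ is $Z$-anchored,
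then $Y$ is $(Z\cup V(J))$-anchored.

\subsection{Polynomial-time computations}\label{s:poly}

Suppose we have fixed the links and forest edges of a subgraph. It can be made 2EC
by adding their twins if and only if it is connected and each of its bridges is a
forest edge with a twin. The cheapest completion adds exactly the twins of the
bridges. So we never have to enumerate twins. We also use the following result
of Edmonds; see \cite[Chapter~53]{Schrijver}.

\begin{theorem}\label{thm:edmonds}
Given a digraph with nonnegative arc costs and a root $\rho$, one can find in
polynomial time a cheapest arc set that enters every nonempty node set avoiding
$\rho$ at least twice, provided such an arc set exists.
\end{theorem}

\section{Outline of the algorithm}\label{s:outline}

The algorithm depends on an offset $a\in\{0,\dots,k^4-1\}$ and a number of levels
$T\ge0$. The offset defines the scales $\lambda_i=\Lambda^aW^{i-1}$ for $i\ge0$.
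We run the algorithm for polynomially many pairs $(a,T)$ and keep the cheapest
output.

\medskip\noindent
\fbox{\begin{minipage}{0.95\textwidth}
\textbf{Algorithm (outline)}
\begin{itemize}
\item[(0)] Pre-process the input to get a $\lambda_1$-separated instance $G_1$
(Section~\ref{s:pre}).
\item[(1)] For $i=1,\dots,T$:
\begin{itemize}
\item[(1.1)] find anchors $Z_i$ and a $Z_i$-anchored subgraph $H_i$ of $\Gl_i$ by
local search (Section~\ref{s:local});
\item[(1.2)] contract the blocks of $H_i$ and price its bridges, to get a
$\lambda_{i+1}$-separated instance $G_{i+1}$ (Section~\ref{s:bridge}).
\end{itemize}
\item[(2)] By enumeration, find a cheapest solution $S_{T+1}$ of $G_{T+1}$ among
those with at most $\Lambda W$ links. If there is none, abandon the pair $(a,T)$.
\item[(3)] For $i=T,\dots,1$, lift $S_{i+1}$ to a solution $S_i$ of $G_i$
(Section~\ref{s:bridge}). Output $S_1$, with the pre-processing undone.
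\end{itemize}
\end{minipage}}
\medskip

The links of $G_{i+1}$ are heavy links of $G_i$ and keep their costs. The
analysis of a single level is given by Propositions~\ref{prop:local}
and~\ref{prop:bridge}. We prove Theorem~\ref{thm:main} in Section~\ref{s:glue}
by summing over the levels.

\section{Pre-processing}\label{s:pre}

Contract each block of the subgraph of zero-cost edges. By
Lemma~\ref{lem:uncontract} this does not change the optimum, and a solution can
be expanded at no cost. The remaining zero-cost edges form a forest $F$. All other
edges are links, and there are no twins. Scale the costs so that every link costs
more than~1, and note that $\lambda_0<1$.

Next, for every $i\ge1$, raise each cost in the interval
$(\lambda_i,\Lambda\lambda_i)$ to $\Lambda\lambda_i$. Call the result $G_1$. It is
$\lambda_1$-separated, and no link cost lies in any of these intervals.

\begin{lemma}\label{lem:offset}
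For some offset $a$ we have $\opt(G_1)\le(1+\frac1k)\,\opt$, where $\opt$ refers
to the scaled costs before they are raised.
\end{lemma}
\begin{proof}
Each edge is raised for at most one of the $k^4$ offsets. So for some offset the
raised edges of a fixed optimal solution have total cost at most $\opt/k^4$. Their
costs grow by a factor of at most $\Lambda=k^3$.
\end{proof}

From now on we fix this offset and write $\opt$ for $\opt(G_1)$. We analyze the run
in which $T$ is the least nonnegative integer with $\opt<\Lambda\lambda_{T+1}$.
Thus
\begin{equation}\label{eq:T}
\opt<\Lambda W\lambda_T,\qquad\text{and}\qquad
\lambda_T\le\opt/\Lambda\ \text{ if }T\ge1 .
\end{equation}
This $T$ is bounded by a polynomial in the input size.

\section{Local search}\label{s:local}

In this section $G$ is a $\lambda$-separated instance. We prove the following.

\begin{proposition}\label{prop:local}
In polynomial time we can find $Z\subseteq V$ and a $Z$-anchored subgraph $H$ of
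$\Gl$ that contains $F$, has the same connected components as $\Gl$, and satisfies:
\begin{enumerate}[(a)]
\item $K\lambda|Z|\le2\mu(G)$;
\item for every $Z'\subseteq V$ and every $(Z\cup Z')$-anchored
$Y\subseteq E(\Gl)$,
\[
\cost(H)\le\beta\,\cost(Y)+2\beta K\lambda|Z'|+\lambda|Z| .
\]
\end{enumerate}
\end{proposition}

In (b), the competitor $Y$ does not pay the price $K\lambda$ for the anchors in $Z$.
This is what later allows us to compare $H$ with a mixture of $H$ and an optimal
solution.

\subsection{The potential and the moves}

Each edge of $\Gl$ gives two opposite arcs. A \emph{state} is a pair $(D,Z)$, where
$D$ is a set of these arcs that enters every nonempty $X\subseteq V-Z$ at least
twice. Two arcs entering the same set come from different edges. Hence the set
$\bar D$ of edges that have an arc in $D$ is $Z$-anchored. Call an edge
\emph{single} or \emph{double} according to the number of its arcs in $D$, and put
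\[
\Phi(D,Z)=\cost(\text{single edges})+\tfrac32\,\cost(\text{double edges})
+K\lambda|Z| .
\]
A single edge gives its cost to the head of its arc. A double edge gives half of
its cost to each end. Let $s(v)$ be the total received by $v$. Then
$s(V)=\cost(\bar D)$.

\begin{lemma}\label{lem:start}
A state with $\Phi\le2\mu(G)$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Give each arc the cost of its edge. Add a root $\rho$ with two arcs of cost
$K\lambda$ to every node, and apply Theorem~\ref{thm:edmonds}. If $(Y,Z)$ attains
$\mu(G)$, then all arcs of $Y$ together with all arcs from $\rho$ to $Z$ are
feasible and cost $2\mu(G)$. In the computed arc set, make the heads of the arcs
from $\rho$ the anchors, and let $D$ consist of the other arcs. This is a state,
and its potential is at most the cost of the arc set.
\end{proof}

\begin{defn}
A \emph{move} is a triple $(S,P,Z^+)$ with $S,Z^+\subseteq V$ and
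$P\subseteq E(\Gl[S])$, such that $P$ has at most $4\ell$ links,
$|Z^+|\le4\ell+2$, and $|\delta_P(X)|\ge2$ for every nonempty
$X\subseteq S-(Z\cup Z^+)$. Its \emph{gain} is
$s(S)-\frac32\cost(P)-K\lambda|Z^+|$. To apply it, delete from $D$ all arcs with
head in $S$, add both arcs of every edge of $P$, and add $Z^+$ to $Z$.
\end{defn}

\begin{lemma}\label{lem:move}
Applying a move gives a state and decreases $\Phi$ by at least the gain. A move of
maximum gain can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $X\subseteq V-(Z\cup Z^+)$ be nonempty. If $X\cap S=\emptyset$, then no arc
entering $X$ is deleted. Otherwise two arcs of $P$ enter $X$. So the result is a
state.

Deleting the arc of a single edge $e$ lowers $\Phi$ by $\cost(e)$. Deleting one arc
of a double edge lowers it by $\frac12\cost(e)$, and deleting both lowers it by
$\frac32\cost(e)$. So the deletions lower $\Phi$ by at least $s(S)$. The additions
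raise it by at most $\frac32\cost(P)+K\lambda|Z^+|$.

To find the best move, enumerate $Z^+$ and the set $A$ of links of $P$. We may
assume $S\supseteq Z\cup Z^+$. In $(V,F\cup A)$, contract $Z\cup Z^+$ to one node
$\rho$. The blocks in the connected component of $\rho$ form a tree, which we root
at the block of $\rho$.

Consider a rooted subtree all of whose edges are forest edges with twins. It gives
a move: let $S$ be the union of its blocks, and let $P$ consist of these twins and
the edges of $F\cup A$ inside $S$. Conversely, take any move with these $A$ and
$Z^+$. After the contraction, $(S,P)$ is 2EC. So the blocks that meet $S$ form a
rooted subtree, and each edge of this subtree is a forest edge whose twin is in
$P$. The move given by this subtree has at least the same gain. It therefore
suffices to find a rooted subtree that maximizes the $s$-value of its blocks minus
$\frac32$ times the cost of its twins. One pass from the leaves to the root does
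this.
\end{proof}

We start with the state of Lemma~\ref{lem:start} and apply moves of gain at least
$\lambda$ for as long as possible. Since $\mu(G)\le K\lambda|V|$, there are at most
$2K|V|$ iterations.

\subsection{Analysis of a local optimum}

The next lemma is the source of improving moves. For a subgraph $B$ of a graph with
node values $s$, write $w(B)=s(V(B))-\beta\,\cost(B)$.

\begin{lemma}\label{lem:dense}
Let $R$ be a 2EC graph with nonnegative edge costs and nonnegative node values $s$,
in which some edges are marked. Suppose $w(R)\ge0$. Then $R$ has a subgraph $B$
with at most $4\ell$ marked edges such that one of the following holds:
\begin{enumerate}[(i)]
\item $B$ is a 2-ECSS of $R$;
\item $w(B)\ge0$, $B$ has at least $\ell$ marked edges, and $B$ becomes 2EC when
two of its nodes (possibly equal) are identified.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a 2EC subgraph $B$ a \emph{cell} if $w(B)\ge0$ and $B$ has at most $\ell$ marked
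edges. Single nodes are cells. Choose as few cells as possible whose node sets
partition $V(R)$. If there is just one, then (i) holds.

Otherwise contract each cell to get a 2EC graph $R'$. For a cycle $C$ of $R'$, let
$\hat C$ be the union of $C$ and the cells on it. Take a list of cycles of $R'$ as in
Theorem~\ref{thm:cover}. A node of degree $d$ lies on $2d\ge4$ cycles of the list.
Since $w$ is nonnegative on cells,
\[
\sum_C w(\hat C)\ \ge\ 4\Big(\sum_{\text{cells }B}w(B)-\beta\,\cost(R')\Big)
\ \ge\ 4w(R)\ \ge\ 0 .
\]
Choose $C$ with $w(\hat C)\ge0$. The graph $\hat C$ is 2EC. By the choice of the
partition it is not a cell, so it has at least $\ell+1$ marked edges.

Write $\hat C$ cyclically as $B_1,e_1,\dots,B_q,e_q$. Each pair $(B_t,e_t)$ has at
most $\ell+1$ marked edges. Split the pairs into consecutive groups, closing a group
as soon as it has $\ell+1$ marked edges and adding any remainder to the last group.
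Every group has between $\ell+1$ and $3\ell+1$ marked edges. For some group the sum
of $w(B_t)-\beta\,\cost(e_t)$ is nonnegative. Let $B$ be that group without its last
edge $e_t$. Then $B$ is a path of cells with $w(B)\ge0$. It becomes 2EC when a node
of its first cell is identified with a node of its last cell, so (ii) holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $(D,Z)$ be the final state. Then $K\lambda|Z|\le\Phi\le2\mu(G)$, which is (a).
Every connected component of $(V,\bar D\cup F)$ contains an anchor. So adding at
most $|Z|-1$ light links gives a graph $H$ with the same components as $\Gl$. For (b)
it remains to show
\begin{equation}\label{eq:local}
s(V)<\beta\,\big(\cost(Y)+2K\lambda|Z'|\big)+\lambda .
\end{equation}

Suppose this fails. Form $R$ from $(V,Y)$ by adding a node $\rho$ with $s(\rho)=0$.
Join $\rho$ to each node of $Z$ by two edges of cost zero, and to each node of $Z'$
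by two edges of cost $K\lambda$. Then $R$ is 2EC and $w(R)\ge\lambda$. Mark the links
and the new edges of cost $K\lambda$. Every marked edge costs at least $\lambda/W$.

Take $B$ from Lemma~\ref{lem:dense}, and let $(S,P)$ be $B-\rho$. Let $Z^+$ consist
of the nodes joined to $\rho$ by a marked edge of $B$. In case (ii), also put the
two identified nodes in $Z^+$, omitting $\rho$ if it is one of them. A nonempty set
$X\subseteq S-(Z\cup Z^+)$ is left by at least two edges of $B$, and none of these
ends at $\rho$. So $(S,P,Z^+)$ is a move.

In case (i) its gain is at least $s(V)-\frac32\cost(B)\ge w(R)\ge\lambda$. In case
(ii) its gain is at least
\[
s(S)-\tfrac32\cost(B)-2K\lambda\ \ge\ \frac{\cost(B)}k-2K\lambda\ \ge\
\frac{\ell\lambda}{kW}-2K\lambda\ =\ K\lambda .
\]
Both cases contradict the termination of the search.
\end{proof}

\section{Bridge covering}\label{s:bridge}

Let $G$ be $\lambda$-separated, and let $H$ and $Z$ be as in
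Proposition~\ref{prop:local}. An edge $f\in E(\Gl)-H$ \emph{covers} a bridge $e$ of
$H$ if $e$ lies on a cycle of $H+f$.

The next instance $G'$ has one node for each block of $H$. Its forest $F'$ consists
of the bridges of $H$, now with cost zero. Its links are the heavy links of $G$ that
join different blocks. A bridge $e$ gets a twin if some edge covers it, and the cost
$p(e)\ge0$ of this twin is defined in Section~\ref{s:plans}. The section proves the
following result.

\begin{proposition}\label{prop:bridge}
The graph $G'$ can be computed in polynomial time and has these properties.
\begin{enumerate}[(a)]
\item \textup{(Lifting.)} Let $U$ be a set of twins of $G'$, and let $J$ be a set of
additional edges on $V(G)$, not necessarily from $G$. Suppose $F'\cup U\cup J$ is 2EC
on the nodes of $G'$. Then in polynomial time we can find $Y\subseteq E(\Gl)$,
containing $F$, such that $Y\cup J$ is 2EC on $V(G)$ and
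\[
\cost(Y)\le\cost(H)+\cost(U)+2k\lambda|J| .
\]
\item \textup{(Projection.)} Let $Q$ be a solution of $G$, let $J$ be its set of heavy
links, and let $m$ be the cost of its light links. Then there are a solution $Q'$ of
$G'$ whose links belong to $J$, and a $(Z\cup V(J))$-anchored $Y\subseteq E(\Gl)$,
such that
\[
\cost(Y)+\cost(Q')\le\cost(Q)+\tfrac4k\big(\cost(H)+m\big)+8k\lambda\big(|Z|+|J|\big).
\]
\end{enumerate}
\end{proposition}

In particular, (b) shows that $G'$ is 2EC, so it is an instance.

\subsection{Spines, patches and plans}\label{s:plans}

Every leaf of the forest $F'$ contains an anchor, because $H$ is $Z$-anchored. Hence
$F'$ splits into at most $2|Z|$ edge-disjoint paths whose interior nodes have degree
two in $F'$. We call these paths \emph{spines}.

Write a spine as $B_0,e_1,B_1,\dots,e_d,B_d$. For $0<i\le j<d$, let $V[i,j]$ be the
set of nodes in the blocks $B_i,\dots,B_j$, and let $H[i,j]$ be the subgraph of $H$
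that it induces. The bridges of the spine covered by any one edge are consecutive. A
twin covers at most one bridge.

\begin{defn}
Let $0<i<j<d$, and suppose that $e_{i+1},\dots,e_j$ can be covered by at most $k$
light links. A \emph{patch} on $[i,j]$ is a 2EC subgraph $P$ of $\Gl$ with node set
$V[i,j]$ that contains all forest edges inside $V[i,j]$, and whose links are the union
of three sets, each possibly empty:
\begin{itemize}
\item the links of $H[i,i']$, for some $i'$ with $i\le i'\le j$;
\item the links of $H[j',j]$, for some $j'$ with $i\le j'\le j$;
\item at most $k^2W$ further light links.
\end{itemize}
Its \emph{price} is $\max\{0,\ \cost(P)-\cost(H[i,j])\}$.
\end{defn}

There are polynomially many choices for the links. So by Section~\ref{s:poly}, a
cheapest patch on $[i,j]$, if there is one, can be found in polynomial time.

\begin{defn}
A \emph{plan} for a spine is a partition of its bridges into intervals, together with
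one \emph{item} for each interval. The item of $e_{i+1},\dots,e_j$ is either an edge
that covers all these bridges, priced at its cost, or a patch on $[i,j]$. A bridge
that no edge covers is an interval by itself, with no item and price zero. Two adjacent
intervals may not both have patches. The price of a plan is the sum of the prices of
its intervals.
\end{defn}

For each spine we compute a cheapest plan by dynamic programming along the spine. If
$e$ is the first bridge of an interval, let $p(e)$ be the price of that interval. For
all other bridges let $p(e)=0$.

The patches of these plans have pairwise disjoint node sets. An interval with two or
more bridges has a light link or a patch as its item, so it can be covered by at most
$k$ light links. Since the plan is cheapest, such an interval has price at most
$k\lambda$.

A \emph{local plan} for a subpath $B_x,e_{x+1},\dots,e_y,B_y$ of a spine is defined
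like a plan, but for the bridges $e_{x+1},\dots,e_y$ only. It may use a patch on
$[i,j]$ only if $x<i<j<y$.

\begin{lemma}\label{lem:exchange}
Every local plan for this subpath has price at least
$\sum_{t=x+1}^{y}p(e_t)-2k\lambda$.
\end{lemma}
\begin{proof}
Remove from the cheapest plan all intervals that meet $\{e_{x+1},\dots,e_y\}$. This
saves at least $\sum_t p(e_t)$. The removed intervals may extend beyond the subpath on
each of its two sides. Each such overhang is part of an interval with at least two
bridges, so it can be covered by at most $k$ light links. Use these links on the
overhangs and the local plan on the subpath. The result is a plan, because the first
and last items of the local plan are not patches. It cannot be cheaper than the
original plan.
\end{proof}

Given an edge set $J$ such that $H\cup J$ is connected, call a bridge of $H$
\emph{exposed} if it is also a bridge of $H\cup J$. We use the following observation
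twice.
\begin{itemize}
\item[$(*)$] If an interior block of a spine contains no node of $V(J)$, then its two
bridges are both exposed or both not exposed.
\end{itemize}
Indeed, these two bridges form a cut of $H\cup J$, so a cycle through one of them uses
the other.

\subsection{Lifting a solution}

\begin{proof}[Proof of Proposition~\ref{prop:bridge}(a)]
The graph $H\cup J$ is connected. Each of its bridges is an exposed bridge of $H$ whose
twin lies in $U$. Start from $H$ and apply the item of every interval that contains an
exposed bridge. An edge is simply added, and a patch on $[i,j]$ replaces $H[i,j]$. Let
$Y$ be the result.

Every exposed bridge is either covered by an added edge or has both ends in an applied
patch. So contracting the node sets of the applied patches in $Y\cup J$ gives a 2EC
graph. The patches are 2EC, so $Y\cup J$ is 2EC by Lemma~\ref{lem:uncontract}.

The applied intervals whose first bridge is exposed have total price at most
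$\cost(U)$. Any other applied interval contains a bridge that is not exposed, followed
by one that is. By $(*)$, the block between them contains a node of $V(J)$. So there
are at most $2|J|$ such intervals, and each has price at most $k\lambda$.
\end{proof}

\subsection{Projecting a solution}

Fix $Q$, $J$ and $m$ as in part (b). The graph $H\cup J$ is connected, since $H$ has the
same components as $\Gl$. No edge of $J$ is a bridge of $H\cup J$: its cut would contain
no edge of $\Gl$, and so only one edge of $Q$.

Cut each spine at the interior blocks that contain a node of $V(J)$. This gives at most
$2|Z|+2|J|$ subpaths. By $(*)$, either all bridges of a subpath are exposed or none is.
Call the subpaths of the first kind \emph{stretches}. For each stretch we build a local
plan from $Q$. We then show that almost all of its price can be removed from $Q$ if we
only require the result to be anchored.

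\paragraph{Covering a stretch.}
Fix a stretch $B_x,e_{x+1},\dots,e_y,B_y$. Deleting its bridges splits $H\cup J$ into
$y-x+1$ components. Number them $x,\dots,y$ in order, and call the number of the
component of a node its \emph{position}. For $x<j<y$, the nodes of position $j$ are
exactly those of $B_j$. Let $h^\circ$ be the cost of the edges of $H$, and $m^\circ$ the
cost of the light links of $Q$, that have both ends in these interior blocks.

For $x<j\le y$, let $C_j$ be the set of edges of $Q\cup H$ that join a position below
$j$ to a position at least $j$. This cut contains no edge of $J$, and $e_j$ is its only
edge from $H$. As $Q$ is 2EC, some edge of $Q-H$ lies in $C_j$ and hence covers $e_j$.

An edge of $Q-H$ with ends at positions $a<b$ has \emph{span} $[a,b]$. Among these
edges, discard each one whose span is strictly contained in another span. Also discard
each twin whose bridge is covered by a light link of $Q-H$. The remaining edges still
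cover the stretch. Choose an inclusion-minimal cover $f_1,\dots,f_u$ among them, with
spans $[a_t,b_t]$, in order from left to right. Then both $a_t$ and $b_t$ increase
strictly, and
\begin{equation}\label{eq:spans}
a_1=x,\qquad b_u=y,\qquad a_{t+1}\le b_t<a_{t+2}.
\end{equation}
If $f_t$ is a twin, then it is the twin of some $e_j$, and $C_j=\{e_j,f_t\}$.

\paragraph{Runs and gates.}
Number the light links among $f_1,\dots,f_u$ from left to right, and fix a shift
$\sigma\in\{1,\dots,k\}$. Those whose number is congruent to $\sigma$ modulo $k$ are
\emph{dividers}. A light link $f_t$ is \emph{inner} if it lies strictly between two
dividers, and \emph{outer} otherwise. At most $2k$ links are outer.

A \emph{run} is a maximal sequence $f_q,\dots,f_r$ of consecutive inner light links
that are not dividers. It has fewer than $k$ members, and each of $f_{q-1}$ and
$f_{r+1}$ is a twin or a divider. The \emph{segment} of the run is $V[i,j]$, where
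$i=a_q$ and $j=b_r$. By \eqref{eq:spans} we have $x<i<j<y$, and different runs have
disjoint segments.

The \emph{left gate} of the run is a 2EC graph inside its segment, defined as follows.
\begin{itemize}
\item If $f_{q-1}$ is a divider, the gate is $H[a_q,b_q]+f_q$, and we call $f_q$ a
\emph{gate link}.
\item If $f_{q-1}$ is a twin, then it is the twin of $e_i$. The gate is the single node
at which $e_i$ meets $B_i$.
\end{itemize}
The \emph{right gate} is defined symmetrically. The two gates may overlap.

\begin{claim}\label{cl:gate}
Every edge of $Q$ that joins a position below $i$ to a position at least $i$ ends in
the left gate. The symmetric statement holds for the right gate.
\end{claim}
\begin{proof}
If $f_{q-1}$ is a twin, this follows from $C_i=\{e_i,f_{q-1}\}$. Otherwise, $e_i$ ends in
$B_i$, which is part of the gate. Any other such edge lies in $Q-H$. If it ended beyond
position $b_q$, its span would strictly contain the span of $f_q$.
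\end{proof}

Call a run \emph{small} if the light links of $Q$ inside its segment cost at most
$k^2\lambda$.

\begin{claim}\label{cl:patch}
For a small run, the union $P$ of $Q[V[i,j]]$ and the two gates is a patch on $[i,j]$.
\end{claim}
\begin{proof}
The links of the run cover $e_{i+1},\dots,e_j$. The graph $P$ contains the forest edges
inside the segment and has no heavy link. Apart from links of $H$ in the gates, it has at
most $k^2W$ links. It remains to show that $P$ is 2EC.

Let $X$ be a nonempty proper subset of $V[i,j]$. If $X$ splits a gate, then
$|\delta_P(X)|\ge2$. Otherwise, add to $X$ all nodes of position below $i$ if the left gate
lies in $X$, and all nodes of position above $j$ if the right gate lies in $X$. At least
two edges of $Q$ leave the enlarged set. By Claim~\ref{cl:gate}, they have both ends in
$V[i,j]$, so they belong to $\delta_P(X)$.
\end{proof}

The \emph{saving} of the stretch is the total price of these patches plus the total cost
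of the twins among $f_1,\dots,f_u$.

\begin{claim}\label{cl:shift}
For some shift $\sigma$,
\[
\sum_{t=x+1}^{y}p(e_t)+\cost(\textup{gates})\ \le\
\textup{saving}+\tfrac4k(h^\circ+m^\circ)+4k\lambda .
\]
\end{claim}
\begin{proof}
Build a local plan as follows. Use the patch of Claim~\ref{cl:patch} for each small run.
Assign every other bridge to the first $f_t$ that covers it. That edge is not in a small
run. By \eqref{eq:spans}, the bridges assigned to one edge form an interval.

The patches and twins have total price at most the saving. The outer links cost at most
$2k\lambda$. A run that is not small costs at most $k\lambda$, while the light links of
$Q$ in its segment cost more than $k^2\lambda$. So all such runs together cost at most
$m^\circ/k$. The only other items are inner dividers. Lemma~\ref{lem:exchange} gives
\[
\sum_t p(e_t)\le\text{saving}+\cost(\text{inner dividers})+m^\circ/k+4k\lambda .
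\]

Now average over the $k$ shifts. Inner dividers and gate links are edges $f_t$ with
$1<t<u$, so their ends lie in interior blocks. Each light link is a divider for one shift.
It is a left gate link for at most one shift, and a right gate link for at most one shift.
By \eqref{eq:spans}, each edge of $H$ lies in at most two of the graphs $H[a_t,b_t]$ with
$1<t<u$. Hence the average cost of the inner dividers and gates together is at most
\[
\frac{m^\circ+2(2h^\circ+m^\circ)}{k}.
\]
Some shift does at least as well as the average.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bridge}(b)]
We have seen that every exposed bridge is covered by an edge, so it has a twin in $G'$.
Let $Q'$ consist of $F'$, these twins, and the edges of $J$ that join different blocks.
It is a solution of $G'$, and
\begin{equation}\label{eq:Qprime}
\cost(Q')\le\cost(J)+\sum_{e\text{ exposed}}p(e).
\end{equation}

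For every stretch, fix the shift given by Claim~\ref{cl:shift}. The segments of all runs
of all stretches are pairwise disjoint. Modify $Q$ in three steps.
\begin{enumerate}[(1)]
\item Add all gates.
\item For each small run whose patch has positive price, replace the patch by $H[i,j]$
together with the gate links of the run.
\item Delete the twins $f_t$ of all stretches.
\end{enumerate}
Call the result $\tilde Q$, and let $Y=\tilde Q-J$. Step (1) pays for the edges of $H$ in
the gates. Step (2) saves the price of each replaced patch, apart from the cost of its
gate links. Hence
\begin{equation}\label{eq:Y}
\cost(Y)\le\cost(Q)-\cost(J)+\cost(\text{all gates})-\text{total saving}.
\end{equation}
Add \eqref{eq:Qprime} and \eqref{eq:Y}, and apply Claim~\ref{cl:shift} to each of the at
most $2|Z|+2|J|$ stretches. Different stretches have disjoint interiors, so
$\sum h^\circ\le\cost(H)$ and $\sum m^\circ\le m$. This gives the inequality in (b).

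It remains to show that $\tilde Q$ is $Z$-anchored, since then $Y$ is
$(Z\cup V(J))$-anchored. We show that $\tilde Q$ is connected, and that each of its
bridges is some $e_t$ that is the only edge of $\tilde Q$ in its cut $C_t$.

After step (1) the graph is 2EC. By Lemma~\ref{lem:uncontract}, after step (2) it is
connected, and each of its bridges is a bridge of one of the replacements. Such a bridge
is an edge $e_t$, with $i<t\le j$, that no gate link of its run covers. So the left gate
lies at positions below $t$, and the right gate lies at positions at least $t$. By
Claim~\ref{cl:gate}, every edge of $Q$ in $C_t$ has both ends in $V[i,j]$. Inside
$V[i,j]$ only $H[i,j]$ and the gate links remain. Thus $e_t$ is the only remaining edge of
$C_t$.

Step (3) deletes edges that are parallel to forest edges, and all forest edges are still
present. So the graph stays connected. A new bridge must be an edge $e_j$ whose twin $f_t$
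was deleted, and in this case $C_j=\{e_j,f_t\}$.

Each side of a cut $C_t$ is left by only one edge of $H$, so it contains an anchor. A
nonempty set $X\subseteq V-Z$ is therefore not a side of any bridge of $\tilde Q$. As
$\tilde Q$ is connected, $|\delta_{\tilde Q}(X)|\ge2$.
\end{proof}

\section{Gluing the levels}\label{s:glue}

We now sum over the levels of the algorithm in Section~\ref{s:outline}. The instance
$G_{i+1}$ is the graph $G'$ of Proposition~\ref{prop:bridge}, built from $G_i$, $H_i$ and
$Z_i$. It is $\lambda_{i+1}$-separated, because its links cost more than
$\lambda_i=\lambda_{i+1}/W$ and because of the pre-processing. In step (3) we apply
Proposition~\ref{prop:bridge}(a) with the twins $U$ and the links $J$ of $S_{i+1}$, and we
set $S_i=Y\cup J$.

Let $Q_1$ be an optimal solution of $G_1$. Applying Proposition~\ref{prop:bridge}(b) to
$Q_i$ gives a solution $Q_{i+1}$ of $G_{i+1}$ and an anchored edge set $Y_i$. Let $J_i$ be
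the set of heavy links of $Q_i$, and let $m_i$ be the cost of its light links. All these
links belong to $Q_1$, and each is light at no more than one level. So
$\sum_i m_i\le\opt$.

The links of $Q_{T+1}$ cost more than $\lambda_T$ each, and at most $\opt$ in total. By
\eqref{eq:T} there are at most $\Lambda W$ of them. So step (2) succeeds, and
\begin{equation}\label{eq:top}
\cost(S_{T+1})\le\cost(Q_{T+1}).
\end{equation}
If $T=0$, the output is optimal for $G_1$, so assume $T\ge1$. Put $H_{T+1}=S_{T+1}$, let
$Z_{T+1}$ consist of any one node of $G_{T+1}$, and define
\[
h=\sum_{i=1}^{T+1}\cost(H_i),\qquad z=\sum_{i=1}^{T}\lambda_i|Z_i| .
\]
The scales grow geometrically, so every link $e$ satisfies
\begin{equation}\label{eq:geo}
\sum_{i\ge1:\ \Lambda\lambda_i\le\cost(e)}\lambda_i\ \le\ \frac{2\,\cost(e)}{\Lambda}.
\end{equation}

\begin{lemma}\label{lem:output}
$(1-4/k^2)\,\cost(S_1)\le h$.
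\end{lemma}
\begin{proof}
Let $n_i$ be the number of links of $S_{i+1}$. Proposition~\ref{prop:bridge}(a) gives
\[
\cost(S_i)\le\cost(H_i)+\cost(S_{i+1})+2k\lambda_in_i .
\]
The links of $S_{i+1}$ cost at least $\Lambda\lambda_i$, and they all remain in $S_1$. So
$\sum_i\lambda_in_i\le2\,\cost(S_1)/\Lambda$ by \eqref{eq:geo}. Now sum over $i$.
\end{proof}

The next lemma shows that the errors caused by the anchors do not accumulate over the
levels.

\begin{lemma}\label{lem:anchors}
$z\le5(h+\opt)/k^2$.
\end{lemma}
\begin{proof}
Fix $i\le T$, and let $U$ be the set of twins in $H_{i+1}$. Let $J$ consist of the links of
$H_{i+1}$ and a cycle of new edges through $Z_{i+1}$, with no new edges if $|Z_{i+1}|=1$.
Attach each new edge to arbitrary nodes of the corresponding blocks of $H_i$. Since
$H_{i+1}$ is $Z_{i+1}$-anchored, the forest of $G_{i+1}$ together with $U$ and $J$ is 2EC.

Proposition~\ref{prop:bridge}(a) gives $Y\subseteq E(\Gl_i)$ such that $Y\cup J$ is 2EC.
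So $Y$ is anchored by $V(J)$ together with any one node. Therefore
\[
\mu(G_i)\le\cost(H_i)+\cost(U)+2k\lambda_i|J|+K\lambda_i(2|J|+1).
\]
Each edge of $J$ contributes at most $3K\lambda_i$ to the right side. Each link of
$H_{i+1}$ costs at least $\Lambda\lambda_i\ge3K\lambda_i$. Hence
\[
\mu(G_i)\le\cost(H_i)+\cost(H_{i+1})+4K\lambda_i|Z_{i+1}| .
\]
Proposition~\ref{prop:local}(a) now gives
\[
\lambda_i|Z_i|\le\tfrac2K\big(\cost(H_i)+\cost(H_{i+1})\big)+8\lambda_i|Z_{i+1}| .
\]
For $i<T$ the last term equals $8\lambda_{i+1}|Z_{i+1}|/W$. For $i=T$ it is at most
$8\,\opt/\Lambda$, by \eqref{eq:T}. Summing, we get $z\le4h/K+8z/W+8\,\opt/\Lambda$, and the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:geo}, $\sum_i\lambda_i|J_i|\le2\,\opt/\Lambda$. Summing
Proposition~\ref{prop:bridge}(b) over the levels gives
\[
\sum_{i=1}^T\cost(Y_i)+\cost(Q_{T+1})\ \le\
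\opt+\frac4k(h+\opt)+8k\Big(z+\frac{2\,\opt}{\Lambda}\Big).
\]
Proposition~\ref{prop:local}(b), with $Y=Y_i$ and $Z'=V(J_i)$, gives
\[
\cost(H_i)\le\beta\,\cost(Y_i)+4\beta K\lambda_i|J_i|+\lambda_i|Z_i| .
\]
Combining these with \eqref{eq:top} and then using Lemma~\ref{lem:anchors}, we obtain
\begin{align*}
h&\le\beta\Big(\opt+\frac4k(h+\opt)+8kz+\frac{16\,\opt}{k^2}\Big)+\frac{8\beta\,\opt}{k}+z\\
&\le\frac32\,\opt+O\Big(\frac1k\Big)(h+\opt).
\end{align*}
For large $k$ this means $h\le(\frac32+O(\frac1k))\,\opt$. By Lemmas~\ref{lem:output}
and~\ref{lem:offset}, the output costs at most $\frac32+O(\frac1k)$ times the optimum of the
input. Choose $k=\Theta(1/\eps)$ large enough.

There are polynomially many runs and levels, and for fixed $k$ each step takes polynomial
time. No instance has more nodes or links than the input. Every twin cost is an integer
combination of link costs of $G_1$, and it is at most $k\lambda_T$. So all numbers have
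polynomial length.
\end{proof}

\end{document}
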